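\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PN}{{\mathcal P}}
\newcommand{\Q}{{\mathcal Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\begin{document}
\title{Severi varieties of plane curves are simply connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Harris, the Severi variety of plane curves of degree $d$ and geometric genus $g$ is irreducible. We prove that the smooth locus of its normalization is simply connected, for all $d$ and $g$. Hence all smooth projective models of a Severi variety are simply connected, and the fundamental group of the space of nodal curves is generated by loops around curves with a cusp, a tacnode, a triple point, or one more node.

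The proof deforms any loop of curves to a loop of line arrangements, by splitting off one line at a time. This loop is then contracted in a complex of graphs.
\end{abstract}

\maketitle

\section{Introduction}

Let $d$ be a positive integer, $g$ an integer between $0$ and $\binom{d-1}{2}$, and $V_{d,g}$ the set of irreducible complex plane curves of degree $d$ and geometric genus $g$ whose only singular points are nodes. This is a smooth variety of dimension $3d+g-1$. Its closure $\overline V_{d,g}$ in the space of all curves of degree $d$ is called a \textit{Severi variety}. Severi asserted in \cite{Sev} that $V_{d,g}$ is connected. His plan was to degenerate any curve to a union of lines, and then to compare the ways of smoothing such a union. The first complete proof was given by Harris in \cite{Ha}. Other proofs are due to Ran \cite{Ra} and, in any characteristic, to Christ, He and Tyomkin \cite{CHT}. Zahariuc treated in \cite{Zah} curves with prescribed contacts along a line.

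The next topological invariant is the fundamental group. For smooth curves, its study was initiated by Dolgachev and Libgober in \cite{DL}, and L\"onne found a presentation in \cite{Lo}. For nodal curves, one knows that $\pi_1(V_{d,g})$ induces all permutations of the nodes (see \cite[Theorem 7.1]{CHT}, and \cite{SI} for a local version). A basic question is whether all loops in $V_{d,g}$ come from degenerations, that is, whether a smooth compactification of $V_{d,g}$ is simply connected. By a theorem of Serre \cite{Ser}, this holds when $V_{d,g}$ is unirational. This covers rational curves, and curves whose nodes can be assigned at general points, so up to about $d^2/6$ nodes (see \cite{AC}). When $d$ is large compared to $g$, one can use the map from $V_{d,g}$ to the moduli space of curves. Neither description is available for the values of $g$ in between. There, to our knowledge, even the vanishing of the irregularity has not appeared in the literature. It is predicted by the conjecture of Diaz and Harris \cite{DH1} that $\mathrm{Pic}(V_{d,g})$ is torsion.

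In this paper we answer the question for all $d$ and $g$, in a stronger form: the smooth locus of the normalization of $\overline V_{d,g}$ is already simply connected (Theorem \ref{main}). To do so, we carry out Severi's plan for loops of curves. We fix the points of the curves at infinity, so that all curves which occur are reduced. We then force the curves of a loop to contain their asymptotes, one after the other. We end up with a loop of line arrangements, which is encoded by a sequence of graphs related by \textit{slides}.

Several ingredients are classical. Splitting off a line by specializing linear conditions goes back to Ran \cite{Ra} and to Caporaso and Harris \cite{CH}, and our inequality (\ref{ineq}) is a variant of their dimension count. Our other dimension estimates follow the method of Arbarello and Cornalba \cite{AC} and Zariski \cite{Zar}. Loops are moved by the Lefschetz theorem of Deligne \cite{De}, applied to a linear section which we degenerate as in the algorithm of St\"uckrad and Vogel \cite{SV}.

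\vspace{2ex}

Section \ref{convention} fixes the notation. Slide complexes are defined in section \ref{slides}, where the main theorems are stated. Section \ref{partial} deals with deformations of partial normalizations of plane curves, and section \ref{proofs} contains the proofs of the theorems. Consequences are drawn in section \ref{application}, and section \ref{further} lists some questions that we leave open.

\section{Conventions}\label{convention}

\subsection{Graphs}

All graphs have vertex set $\{1,\ldots,d\}$, and have neither loops nor multiple edges. We write $ab$ for the pair $\{a,b\}$. Two pairs are \textit{adjacent} if they have exactly one common element. The \textit{genus} of a connected graph is its first Betti number.

\subsection{Curves}

We work over $\CC$. Curves are reduced, but may be reducible or disconnected. A curve is \textit{nodal} if all its singular points, if any, are nodes. The \textit{genus} of a projective curve $X$ is $1-\chi(\OO_X)$, and its \textit{geometric genus} is the genus of its normalization. Their difference is the sum of the $\delta$-invariants of the singular points. A point with $b$ branches has $\delta\ge b-1$, with equality if and only if it is isomorphic to the union of the coordinate axes of $\CC^b$. For $b=3$ we call such a point a \textit{tripod}. The miniversal deformation of a tripod has base $(\CC^3,0)$, and all its other fibers are nodal. We refer to \cite[Chapter II]{GLS} for versal deformations.

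The \textit{ramification} of a plane curve is the sum over its branches of their multiplicity minus one. A line is \textit{transverse} to a plane curve of degree $e$ if it meets it in $e$ distinct points.

\subsection{Fundamental groups}

We use the classical topology, and homotopies of paths fix the endpoints. Let $Z$ be a proper closed subvariety of a smooth connected variety $Y$. Then $\pi_1(Y\setminus Z)\to\pi_1(Y)$ is onto. Its kernel is generated by the \textit{meridians} of the codimension 1 components of $Z$, that is, by the loops freely homotopic to the boundary of a small disc transverse to such a component at a general point. We need two further results.

\begin{thm}[Deligne {\cite[\S 1]{De}}, see also \cite{FL}, \cite{GM}]\label{lefschetz}
Let $S$ be a smooth connected variety, $\varphi:S\to\PP^m$ a morphism, and $\Lambda\subset\PP^m$ any linear subspace of codimension less than $\dim\overline{\varphi(S)}$. Then $\Lambda$ has arbitrarily small neighborhoods $U$ such that $\varphi^{-1}(U)$ is non-empty and connected, and $\pi_1(\varphi^{-1}(U))\to\pi_1(S)$ is onto.
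\end{thm}

\begin{lemma}[Nori, {\cite[Lemma 1.5]{No}}]\label{nori}
Let $r:Y\to Y'$ be a dominant morphism of smooth connected varieties, with connected general fiber $Y_0$. Suppose that, outside a subset of codimension 2 of $Y'$, each fiber contains a point where $r$ is a submersion. Then the sequence $\pi_1(Y_0)\to\pi_1(Y)\to\pi_1(Y')\to 1$ is exact.
\end{lemma}

\section{Slide complexes and Severi varieties}\label{slides}

\subsection{Slides of graphs}

A graph tells which nodes of a union of $d$ general lines have to be smoothed. The following move describes how this choice may change when three lines become concurrent.

\begin{defi}
Suppose that $ab$ and $bc$ are edges of a graph and that $ac$ is not. The slide $ab\to ac$ along $bc$ replaces the edge $ab$ by $ac$. We say that it moves $ab$ and $ac$, and that its support is $\{a,b,c\}$.
\end{defi}

\begin{defi}
The slide complex $\K(d,g)$ has a vertex for each connected graph of genus $g$, and an edge for each pair of mutually inverse slides. A 2-cell is attached along
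\begin{itemize}
\item[(C1)] each cycle of slides whose supports lie in a set of at most four vertices spanning a connected subgraph,
\item[(C2)] each square obtained by performing, in both orders, two slides whose supports share at most one vertex.
\end{itemize}
\end{defi}

\begin{exa}
The complex $\K(3,0)$ is a filled triangle, and $\K(d,\binom{d-1}2)$ is a point. A vertex of $\K(4,2)$ is determined by its only missing edge, so the 1-skeleton of $\K(4,2)$ is that of an octahedron.
\end{exa}

\begin{thm}\label{comb}
The complex $\K(d,g)$ is connected and simply connected.
\end{thm}

Connectedness is the combinatorial step of Severi's argument, see \cite[Section 7]{CHT} or \cite{BT}.

\subsection{Loops of plane curves}

We denote by $Y_{d,g}$ the smooth locus of the normalization of $\overline V_{d,g}$. It contains $V_{d,g}$ as a dense open subset.

\begin{thm}\label{main}
For any $d\ge1$ and any $0\le g\le\binom{d-1}2$, the variety $Y_{d,g}$ is simply connected. So is its open subset corresponding to reduced curves.
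\end{thm}

\begin{rem}
This is stronger than the simple connectedness of a smooth projective model. For instance, the surface $xyz=w^3$ in $\PP^3$ is rational, but its smooth locus has fundamental group $\ZZ/3\ZZ$.
\end{rem}

We deduce Theorem \ref{main} from an affine version. Write $\PP^2=\CC^2\cup L_\infty$, fix distinct points $p_1,\ldots,p_d$ on $L_\infty$, and let $u_j$ be a linear form on $\CC^2$ whose zero line passes through $p_j$. Let $\Aff$ be the affine space of polynomials
$$F=u_1\cdots u_d+\text{terms of degree less than }d .$$
We view its points as projective curves. Each of them is transverse to $L_\infty$, hence reduced. The homotheties of $\CC^2$ define an action of $\CC^*$ on $\Aff$. Its weights are positive, and its only fixed point is $o=u_1\cdots u_d$.

\begin{thm}\label{affine}
If $p_1,\ldots,p_d$ are general, then the smooth locus of the normalization of the closure of $V_{d,g}\cap\Aff$ in $\Aff$ is connected and simply connected.
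\end{thm}

Theorem \ref{affine} follows from Theorem \ref{comb} and Proposition \ref{comparison}, both proved in section \ref{proofs}.

\section{Partial normalizations}\label{partial}

\subsection{Dimension estimates}

\begin{lemma}\label{dim}
Let $L$ be a line containing none of the $p_j$. Consider the curves in $\Aff$ of geometric genus $h$ with exactly $n$ branches centered on $L$, and put $t=d+h+n-1$.
\begin{enumerate}
\item These curves form a set of dimension at most $t$.
\item Those which are not nodal, or are singular at a point of $L$, form a set of dimension at most $t-1$.
\item Those with ramification at least 2, or with three branches through one point of $L$, form a set of dimension at most $t-2$.
\end{enumerate}
In particular, a family of curves of geometric genus $h$ in $\Aff$ has dimension at most $2d+h-1$, and in case of equality its general member is nodal.
\end{lemma}

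\begin{proof}
Take an irreducible subvariety of one of these sets. Near a general point $C$, the normalizations form a smooth family. In this family the points above $L$ and above the singular points are sections, with constant multiplicities and contact orders. Choose coordinates with $L=\{y=0\}$. A tangent vector at $C$ gives, locally on the normalization $\widetilde C$, a variation $(\dot x,\dot y)$ of the parameterization. The form
$$\eta=\frac{\dot x\,dy-\dot y\,dx}{y}$$
is globally defined on $\widetilde C$ and determines the tangent vector. It has at most simple poles at the $p_j$, since these points are fixed. A branch of multiplicity $\mu$ centered on $L$ can be parameterized in the family by $y=z^m$ and $x=x_0+O(z^\mu)$. There $\eta=m\dot x\,dz/z$ has at most a simple pole, with residue $m\dot x_0$. So the tangent space embeds in $H=H^0(\omega_{\widetilde C}(\Delta))$, where $\Delta$ is the reduced divisor above $L\cup L_\infty$. Since $\dim H=t$, this proves (1).

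Each component of $\widetilde C$ contains some $p_j$, so the residues of an element of $H$ above $L$ are arbitrary. If $b$ branches pass through one point of $L$, then they have the same $\dot x_0$. This imposes $b-1$ independent conditions on $\eta$.

Let $H_0\subset H$ be the space of forms without poles above $L$. If $\eta\in H_0$, then $\eta$ vanishes to order $\mu-1$ on each branch of multiplicity $\mu$. A component with a singular branch has degree at least 3, so $H_0$ is very ample on it. Hence ramification at least 1 (resp. 2) imposes at least one (resp. two) conditions.

Finally, suppose that two tangent smooth branches, or three smooth branches, pass through a point outside $L$. The values of $\eta$ on them are determined by the velocity of this point, so they satisfy a linear relation. A component carrying $b$ of these branches has degree at least $b$, so $\Delta$ has degree at least $b+1$ on it. The corresponding values of an element of $H$ are therefore arbitrary, and the relation is a non-trivial condition.
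\end{proof}

\subsection{Singular points of multiplicity at most three}

Let $X$ be a germ of curve of multiplicity at most 3, not necessarily planar, and let $B$ be the base of its miniversal deformation. The boundary circles of a fiber correspond to the branches of $X$. Mark some smooth branches of $X$. Let $\Sigma\subset B$ be the analytic germ over which the circle of each marked branch is the whole boundary of an irreducible component. We call these components marked as well.

\begin{lemma}\label{local}
\begin{enumerate}
\item The germ $B$ is smooth, the general fiber is smooth, and the fibers which are not nodal occur in codimension at least 2.
\item The general fiber over each irreducible component of $\Sigma$ is nodal.
\item Any two components of $\Sigma$ are joined by a chain of components with the following property. Two consecutive ones have common points, arbitrarily close to $0$, whose fiber has one tripod, lying on a marked component, and otherwise only nodes.
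\item If all branches of $X$ are smooth, then each component of $\Sigma$ contains a component of the germ obtained by marking all of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $X$ has multiplicity 3. A general function $x$ makes $\OO_X$ a free $\CC\{x\}$-algebra of rank 3. Over a local ring, free algebras of rank 3 correspond to binary cubic forms, compatibly with base change (see \cite{Mi}, \cite[Section 4]{GGS}). Above the points where the form is non-zero, the triple cover is its zero scheme in $\PP^1$. The product of $x$ and a form with invertible discriminant defines a tripod. Let $\Phi$ be the form of $X$. Since $x$ extends to any deformation, all deformations of $X$ come from deformations of $\Phi$. So $B$ is smooth, and the forms $\Phi+\theta$, with $\theta$ polynomial of large degree in $x$, make a versal family. In this family, a singular point other than a node imposes four conditions at a given point of $\CC\times\PP^1$. So does the vanishing of the form for a given value of $x$. Together with Bertini's theorem, this proves (1).

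Write $\Phi=x^c\psi_1\cdots\psi_r$, where the $\psi_j$ are not divisible by $x$. Here each marked branch has its own linear factor, and the unmarked branches, if any, share one factor. Let $\mathbf c=(c_1,\ldots,c_r)$ be non-negative integers with sum $c$. A \textit{family of type $\mathbf c$} is a deformation over a smooth germ given by a product $\phi_1\cdots\phi_r$, where $\phi_j$ is a deformation of $x^{c_j}\psi_j$. Any map to $B$ inducing it has its image in $\Sigma$. Conversely, along an arc in $\Sigma$ with parameter $t$, each marked branch gives a linear factor of the form over the fraction field of $\CC\{x,t\}$. By Gauss's lemma, the arc is a family of some type.

Consider the family $\prod(x^{c_j}\psi_j+\theta_j)$, where the $\theta_j$ are forms with constant coefficients. Its general fiber is nodal by Sard's theorem. By openness of versality, $\Sigma$ is smooth at points with nodal fiber. So this family maps into exactly one component $\Sigma_{\mathbf c}$ of $\Sigma$. Any family $\prod\phi_j$ of type $\mathbf c$ is contained, together with the previous one, in the family $\prod(\phi_j+\theta_j)$. By versality, the two given maps to $B$ extend to the smooth base of this larger family. Hence every family of type $\mathbf c$ maps into $\Sigma_{\mathbf c}$, and $\Sigma$ is the union of the $\Sigma_{\mathbf c}$. This proves (2). It also proves (4), since a factorization of $\Phi$ of type $\mathbf c$ can then be refined to a product of linear forms.

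If $b_1+\cdots+b_r=c-1$, then the family $(x-\tau)\prod(x^{b_j}\psi_j+\theta_j)$ has each of the types obtained by adding 1 to one of the $b_j$. Its general fiber has a tripod above $x=\tau$, lying on all the components, and nodes elsewhere. Any two types are related by a sequence of such exchanges, which proves (3).

If $X$ has multiplicity 2, the same proof applies to its Weierstrass polynomial, with $c=0$.
\end{proof}

\subsection{Good partial normalizations}

A \textit{partial normalization} of a curve $C\in\Aff$ is a finite birational morphism $f:X\to C$ from a reduced curve. Choose coordinates such that the equation $F$ of $C$ has degree $d$ in $y$. Over $\CC^2$ one has $\OO_C\subset f_*\OO_X\subset F_y^{-1}\OO_C$, and the spaces $F_y^{-1}\OO_C/\OO_C$ form a vector bundle on $\Aff$. So flat families of partial normalizations are parameterized by a closed subscheme $\PN$ of a union of Grassmann bundles over $\Aff$ (compare \cite{AK}). In particular $\PN$ is proper over $\Aff$, and $\CC^*$ acts on it.

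\begin{defi}
A partial normalization $f:X\to C$ is good if all points of $X$ have multiplicity at most 3, and if the germ $(\PN,f)$ maps smoothly to the product of the miniversal bases of the singular points of $X$.
\end{defi}

By openness of versality, the good points form a $\CC^*$-invariant Zariski open subset $\G$ of $\PN$. Let $\N_f$ be the sheaf of rational 1-forms on $X$ which is generated by $dx$ and $dy$ over $\CC^2$, and allows double poles at the $p_j$.

\begin{lemma}\label{crit}
If $X$ has only points of multiplicity at most 3 and $H^1(\N_f)=0$, then $f$ is good.
\end{lemma}

\begin{proof}
Contraction with $dx\wedge dy$ maps the sections of $f^*T_{\PP^2}$ which are tangent to $C$ at the $p_j$ onto $\N_f$. Suppose given a small extension $A'\to A$ of Artin rings, a deformation of $f$ over $A$, and lifts to $A'$ of the deformations of the singular points. Cover $X$ by affine open sets, so that $f$ is an immersion of a smooth curve on the overlaps. On each open set we can lift the curve in agreement with the given local lifts. We can then lift the map to $\PP^2$, so that it still passes through the $p_j$. On the overlaps these lifts differ by a cocycle with values in $\N_f$. It is a coboundary, so the lifts glue after we correct the maps.
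\end{proof}

\begin{lemma}\label{vanish}
One has $H^1(\N_f)=0$ in each of the following cases.
\begin{itemize}
\item[(a)] All branches of $C$ are smooth, and its components $C_j$ can be numbered so that $\sum_b(m_b-1)<2\deg C_j$ for all $j$. Here $b$ runs over the branches of $C_j$ at singular points of $C_1\cup\cdots\cup C_j$, and $m_b$ is the intersection multiplicity of $b$ with the other branches of this curve.
\item[(b)] The curve $C$ has ramification at most 1, and all singular points of $X$ are unions of coordinate axes lying on one component of degree 1.
\item[(c)] The curve $C$ has degree 3 or 4, and no point of multiplicity 4.
\item[(d)] The curve $C$ is the union of a curve $C'$ and a line transverse to it, and the vanishing holds for the part of $X$ above $C'$.
\end{itemize}
\end{lemma}

\begin{proof}
Filter $\N_f$ by the subsheaves of forms which are zero on $C_1,\ldots,C_{j-1}$. Suppose that the $j$-th quotient contains all forms on $\widetilde C_j$ with at most double poles at infinity which vanish on some divisor $R_j$. If $\deg R_j<2\deg C_j$ for all $j$, then $H^1(\N_f)=0$.

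In case (a), let $G$ be a local equation of the other branches meeting $b$. The form $dG$ is zero on them and has order $m_b-1$ on $b$, so we can take $\deg R_j=\sum(m_b-1)$.

In case (b), let $C_1$ be the given line. A function on a branch of $X$ which vanishes at a singular point extends by zero to the other branches. So we can take $R_1=0$, and let $R_j$ be the ramification divisor plus the points where $\widetilde C_j$ is attached to $C_1$. Its degree is at most $\deg C_j+1$, and at most 1 if $C_j$ is a line.

In case (c) we may assume $X=C$, since $\N_{\mathrm{id}}$ has finite colength in $f_*\N_f$. We have to show that the singular scheme of $C$ imposes independent conditions on curves of degree $d-1$. It lies in the complete intersection of two general polars, which is enough if $d=3$. If $d=4$, it is a proper subscheme of this intersection. Otherwise the three partial derivatives would be linearly dependent, and $C$ would be a cone. We conclude by the Cayley--Bacharach theorem (see \cite{EGH}).

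In case (d), the sheaf $\N_f$ is the direct sum of the sheaves of the two parts.
\end{proof}

Let $Z_k\subset\PN$ be the closed set where the components of $C$ through $p_1,\ldots,p_k$ are lines $\ell_1,\ldots,\ell_k$. Put $\G_k=\G\cap Z_k$, so that $\G_0=\G$. We denote by
\begin{itemize}
\item $N_k$ the subset of $\G_k$ where $X$ is nodal,
\item $T_k$ the subset of $\G_k$ where $X$ has one tripod, lying on one of the $k$ lines, and otherwise only nodes.
\end{itemize}

\begin{prop}\label{structure}
\begin{enumerate}
\item The variety $\G$ is smooth, of dimension $2d+g-1$ where $X$ has genus $g$. Its general points are normalizations of nodal curves, and $\G\setminus N_0$ has codimension at least 2.
\item The sets $N_k$ and $T_k$ are smooth, $N_k$ is open and dense in $\G_k$, and the pair $(\G_k,N_k)$ is locally trivial along $T_k$. At a general point of $N_k$, all nodes of $X$ lie on the $k$ lines.
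\item A component of $N_k$ (resp. $T_k$) whose general curve has geometric genus $h$ has dimension $2d+h-1$ (resp. $2d+h-2$).
\item Any path in $\G_k$ with endpoints in $N_k$ is homotopic in $\G_k$ to a path in $N_k\cup T_k$ which meets $T_k$ finitely many times.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{local}, $\G$ is smooth and $X$ is smooth at its general points. The dimension there is at least the Euler characteristic $2d+g-1$ of the normal sheaf of $f$ twisted by $-\sum p_j$. So (1) follows from Lemmas \ref{dim} and \ref{local}.

At a point of $\G_k$, mark the branches which lie on the $k$ lines. Then $\G_k$ is locally the product of a smooth germ and of the germs $\Sigma$ of the singular points of $X$. This gives (2). It also gives (3), since a node has $\delta=1$ and codimension 1, while a tripod has $\delta=2$ and codimension 3.

In a small contractible neighborhood of a point of $\G_k$, the trace of $N_k$ on each local irreducible component is connected. By Lemma \ref{local}(3), applied to one singular point at a time, these traces are connected to each other through points of $T_k$. We get (4) by covering the path with finitely many such neighborhoods.
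\end{proof}

\section{Proof of Theorems \ref{comb}, \ref{main} and \ref{affine}}\label{proofs}

From now on the points $p_1,\ldots,p_d$ are general. A \textit{nodal arrangement} is a partial normalization of a nodal union of $d$ lines in $\Aff$. It is good by Lemmas \ref{crit} and \ref{vanish}(a).

\subsection{Splitting off a line}

\begin{prop}\label{split}
Let $k<d$, and let $S$ be a connected component of $N_k$. Then the closure of $S$ meets $\G_{k+1}$. If $d\ge3$, any path in $S$ joining two nodal arrangements is homotopic in $\G_k$ to a path in $\G_{k+1}$.
\end{prop}

\begin{proof}
We may assume that $S\not\subset Z_{k+1}$. Let $\overline S$ be the closure of $S$ in $\PN$. Its curves are of the form $C=\ell_1\cup\cdots\cup\ell_k\cup D$, where $D$ has degree $e=d-k$. Let $h$ be the geometric genus of $D$ at a general point. By Proposition \ref{structure}, the dimension of $S$ is
$$s=k+2e+h-1 .$$
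The general curve $D$ has at most $e-1$ components, so $h\ge2-e$ and $e\le s-1$.

Let $L$ be the tangent line to $C$ at $p_{k+1}$. In suitable coordinates $L=\{y=c\}$, where $c$ is a linear function on $\Aff$, and
$$F(x,c)=a_2x^{d-2}+a_3x^{d-3}+\cdots+a_d ,$$
where $a_i$ is a polynomial of weight $i$ on $\Aff$. If $a_2=\cdots=a_{i-1}=0$, then either $D$ contains $L$, or it meets $L$ in at most $e-i$ points of $\CC^2$, counted with multiplicity. In particular $Z_{k+1}$ is cut out in $\overline S$ by $a_2,\ldots,a_e$. Let $S_i$ be the closure of
$$\left(\overline S\cap\{a_2=\cdots=a_{i-1}=0\}\right)\setminus Z_{k+1},$$
and put $E_i=S_i\cap Z_{k+1}$. Thus $S_2=\overline S$ and $S_{e+1}=\emptyset$.

\vspace{1ex}
\textit{Step 1: an inequality.} Let $f\in E_i$, and write $D=L\cup C'$ for its curve. Denote by $h'$ the geometric genus of $C'$, and by $n$ the number of its branches centered on $L$. Choose an arc $f_t$ in $S_i$, with $f_0=f$ and $f_t\notin Z_{k+1}$ for $t\ne0$. Let $\widehat D_t$ be any flat family of partial normalizations of the curves $D_t$, of genus at most $h$. The normalization of the total space is one such family.

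Suppose that $n_1$ of the $n$ branches meet the component $L$ in $\widehat D_0$. On the other ones, the function $y-c$ has isolated zeros, which persist in $\widehat D_t$. Hence $n-n_1\le e-i$. On the other hand, $\widehat D_0$ has geometric genus $h'-1$ and total $\delta$-invariant at least $n_1$. Hence $h'-1+n_1\le h$. Adding up, we get
\begin{equation}\label{ineq}
\kappa:=h+e-i+1-h'-n\ge0 .
\end{equation}
If $\kappa=0$, then all singular points of $\widehat D_0$ are unions of coordinate axes lying on the component $L$.

\vspace{1ex}
\textit{Step 2: the image of $E_i\setminus\G$ in $\Aff$ has dimension at most $s-i-1$.} By Lemma \ref{dim}, the curves $C$ with given $h'$ and $n$ form a set of dimension at most
$$k+1+(e-1+h'+n-1)=s-i+1-\kappa .$$
Add the lines $\ell_1,\ldots,\ell_k$ to $D$ one after the other, and call a line \textit{special} if it is not transverse to the curve built so far. Among all lines of the plane, this is a condition of codimension 1. Suppose that each singular point of the curve built so far has two smooth branches. Then all but finitely many special lines have a single multiple intersection point, of multiplicity 2. Since $p_1,\ldots,p_k$ are general, the resulting bounds on codimensions remain valid when the directions of the lines are fixed. So by Lemma \ref{dim}, outside a set of dimension at most $s-i-1$, the curve $C$ is of one of the following two kinds.
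\begin{itemize}
\item[(A)] The curve $C'$ is nodal, and smooth along $L$. At most one line is special, and it has a single multiple intersection point, of multiplicity 2.
\item[(B)] One has $\kappa=0$. The curve $C'$ has ramification at most 1, and at most two branches through each point of $L$. No line is special.
\end{itemize}

In case (A), the curve $C$ has only points of multiplicity at most 3. Lemma \ref{vanish}(a) applies if we take first $L$, then the components of $C'$, and then $\ell_1,\ldots,\ell_k$. So $f$ is good.

Consider case (B). On the open subset of $\overline S$ where no line is special, the singular points of $C$ on the $k$ lines are nodes which persist. Whether such a node is normalized in $X$ is a locally constant condition. So the parts of the curves $X$ above $D$ form a flat family of genus $h$ on this open set, and we can use it in Step 1. Since $\kappa=0$, the curve $X$ has only nodes and tripods. Then $f$ is good by Lemma \ref{vanish}(b) and (d).

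\vspace{1ex}
\textit{Step 3: a linear section.} We discard all points above $o$, which a path in $S$ can avoid. For $M$ sufficiently divisible, the polynomials of weight $M$ embed $(\Aff\setminus o)/\CC^*$ in some $\PP^m$, without trisecant lines. We get a morphism $\varphi:\overline S\to\PP^m$. A curve has only finitely many nodal partial normalizations, so $\dim\varphi(\overline S)=s-1$. Replace each $a_j$ by its power of weight $M$. Let $b_2,\ldots,b_{s-1}$ be general among the polynomials of weight $M$ which vanish at the endpoints of the given path, if there is one. Put
$$\Omega=\bigcup_{i=2}^e\ E_i\cap\{b_j=0\text{ for all }j>i\}.$$
This set contains the endpoints. By Step 2, the image of $E_i\setminus\G$ in $\PP^m$ has dimension at most $s-i-2$. It contains no base point of the $b_j$, since nodal arrangements are good. So it is disjoint from the common zeros of $s-i-1$ of them. Hence $\Omega\subset\G_{k+1}$.

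The space $\overline S$ is the product of $\RR_{>0}$ and of a compact semi-algebraic set. So $\Omega$ has an $\RR_{>0}$-invariant open neighborhood $U$ in $\overline S\cap\G$ which retracts onto it by deformation. Define
$$W_i=S_i\cap\{a_j=\varepsilon_jb_j\text{ for }i\le j\le e,\quad b_j=0\text{ for }j>e\}.$$
We choose non-zero numbers $\varepsilon_e,\ldots,\varepsilon_2$, in this order, so that $W_i\subset U$. The set $W_{e+1}$ is empty. Suppose that $\varepsilon_e,\ldots,\varepsilon_{i+1}$ are chosen. If $\varepsilon_i=0$, then a point of $W_i$ lies in $W_{i+1}$ when it is not in $Z_{k+1}$, and in $\Omega$ otherwise. By compactness, $W_i\subset U$ for all small $\varepsilon_i$.

Now $W_2=\varphi^{-1}(\Lambda)$, where $\Lambda$ is a linear space of codimension at most $s-2$, and $W_2$ contains the endpoints. By compactness again, $U$ contains the preimage of a neighborhood of $\Lambda$. Theorem \ref{lefschetz}, applied to $S$, shows that $\Omega$ is non-empty and that the path is homotopic in $S$ to a path in $U$. The latter retracts into $\Omega$.
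\end{proof}

\begin{cor}\label{reach}
Each component of $\G$ contains a nodal arrangement. Each component of $T_k$ contains a point whose curve is a union of lines with one triple point and otherwise only nodes.
\end{cor}

\begin{proof}
By Proposition \ref{split}, each connected component of $\G_k$ meets $\G_{k+1}$. So each component of $\G$ meets $\G_d$, whose general points are nodal arrangements.

Let $T$ be a component of $T_k$, and let $h$ be the geometric genus of its general curve $C$. Remove from $C$ a line $\ell_j$ through the tripod. The remaining curve $C^-$ has degree $d-1$ and geometric genus $h+1$. Since $\ell_j$ joins $p_j$ to a singular point of $C^-$, this curve determines the point of $T$ up to finitely many choices. So $C^-$ moves in a family of dimension $2d+h-2$, which is the maximum allowed by Lemma \ref{dim}. Hence $C^-$ is nodal, and its normalization is a general point of a component of the space $\G$ in degree $d-1$.

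Consider the open subset $Q$ of this component where $C^-$ is nodal, and where each line joining $p_j$ to a node meets $C^-$ in exactly $d-2$ points. It is connected, and contains nodal arrangements by the first assertion. Over $Q$, the choice of the node which defines $\ell_j$ and of the pairs of points to be glued is a finite covering. By Lemma \ref{vanish}(a), the component of this covering which contains our general point maps to $T$. Its points above a nodal arrangement have the required form.
\end{proof}

In the rest of this section we assume $d\ge3$, since all three theorems are obvious otherwise.

\begin{cor}\label{tolines}
Any path in $\G$ joining two nodal arrangements is homotopic to a path in $\G_d$.
\end{cor}

\begin{proof}
Suppose that the path lies in $\G_k$, with $k<d$. By Proposition \ref{structure}(4), we may assume that it lies in $N_k$, apart from finitely many passages through $T_k$. Using local triviality along $T_k$ and Corollary \ref{reach}, we drag each passage to a point whose curve is a union of lines. By Lemma \ref{local}(4), each local component of $\G_k$ at this point contains a local component of $\G_d$. So we may replace the passage by a path in $\G_d$ between two nodal arrangements. Proposition \ref{split} applies to each of the remaining pieces, and gives a homotopic path in $\G_{k+1}$.
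\end{proof}

\subsection{From line arrangements to slide complexes}

We first treat curves of small degree directly.

\begin{lemma}\label{small}
Let $d=3$ or $4$, and $g<\binom{d-1}2$. Let $\Q$ be the set of connected partial normalizations of genus $g$ of curves without points of multiplicity 4. Then $\Q$ is connected and simply connected.
\end{lemma}

\begin{proof}
By Lemma \ref{vanish}(c), $\Q$ is open in $\G$. So it is smooth, and its general points are normalizations of irreducible nodal curves.

Suppose that $g=0$, and let $v_j\in\CC^2$ be a vector pointing to $p_j$. The parameterizations
$$z\longmapsto w+\sum_{j}\frac{r_jv_j}{z-z_j},\qquad w\in\CC^2,\quad r_j\in\CC^*,\quad z_i\ne z_j,$$
form a variety which dominates $\Q$ with connected fibers. Its fundamental group therefore maps onto $\pi_1(\Q)$. It is normally generated by the loops $r_i=\varepsilon$ and $r_i=r_j=z_i-z_j=\varepsilon$, where $\varepsilon$ turns around $0$ and the other parameters are fixed. Blowing up the point $z=z_i$, $\varepsilon=0$ extends each of these families over $\varepsilon=0$. The central fiber has two smooth rational components, and the exceptional one is mapped to a line or to a conic. This fiber is a point of $\Q$, so the loops are contractible.

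Otherwise $d=4$, and $\delta=3-g$ is 1 or 2. Let $\zeta\subset\CC^2$ be a subscheme of length $\delta$, with ideal $I_\zeta$. The quotient $\CC[x,y]/I_\zeta^2$ has dimension $3\delta$ and is spanned by polynomials of degree at most 3. So the pairs $(F,\zeta)$ with $F\in\Aff\cap I_\zeta^2$ form an affine bundle, of total dimension $10-\delta$, over the Hilbert scheme of $\delta$ points of $\CC^2$. This bundle is simply connected. It remains so after removing the pairs where $F$ has a point of multiplicity at least 3, which form a set of dimension at most 6. For the other pairs, write locally $I_\zeta=(u,v)$ and $F=\alpha u^2+\beta uv+\gamma v^2$. The coefficients $\alpha,\beta,\gamma$ have no common zero on $\zeta$, so blowing up $\zeta$ gives a flat family of partial normalizations. The resulting morphism to $\Q$ is birational, hence surjective on fundamental groups.
\end{proof}

Let $\G^g$ be the open and closed subset of $\G$ where $X$ is connected of genus $g$.

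\begin{prop}\label{comparison}
There is a continuous map $\Psi:\K(d,g)\to\G^g$ whose image meets every component, and such that any path joining the images of two vertices is homotopic to the image of a path.
\end{prop}

\begin{proof}
The unions of $d$ lines in $\Aff$ form a space $\CC^d$, in which the lines $a$, $b$, $c$ are concurrent along a hyperplane $H_{abc}$. Let $\LL$ be the complement of the pairwise intersections of these hyperplanes. It is simply connected, and each $H_{abc}\cap\LL$ is connected. Given a connected graph $\Gamma$ of genus $g$, glue the lines $a$ and $b$ at their intersection point whenever $ab$ is an edge. If three concurrent lines span exactly two edges, the flat limit of this curve has a tripod, whichever these two edges are. If they span three edges, it has a planar triple point. By Lemma \ref{vanish}(a), we get a map $\iota_\Gamma:\LL\to\G^g$.

Fix a general point $A$ of $\LL$, and put $\Psi(\Gamma)=\iota_\Gamma(A)$. If $\Gamma$ and $\Gamma'$ differ by a slide with support $\{a,b,c\}$, then $\iota_\Gamma=\iota_{\Gamma'}$ on $H_{abc}$. We map the slide to a path from $A$ to $H_{abc}$ followed under $\iota_\Gamma$, and then backwards under $\iota_{\Gamma'}$. Its homotopy class does not depend on the chosen path. The two required properties follow from Corollaries \ref{reach} and \ref{tolines} and from Proposition \ref{structure}(4) with $k=d$, since a path in $N_d\cup T_d$ can be perturbed so as to lie above $\LL$. It remains to extend $\Psi$ to the 2-cells.

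For a cell (C2), choose a union of lines with exactly two triple points, given by the two supports. The maps $\iota_\Gamma$ of the four corners extend to it, and take there the same value, a curve with two tripods. This is a good point by Lemma \ref{vanish}(a), where the common line, if any, is taken first. The square is freely homotopic to a loop in a small neighborhood of this smooth point, so it is contractible.

For a cell (C1), let $I$ be the corresponding set of vertices. The lines indexed by $I$ describe a loop in the space $\Q$ defined by the points $p_j$, $j\in I$. By Lemma \ref{small}, this loop bounds a disc in $\Q$. Shrink all curves of the disc by a homothety of small ratio, and add fixed general lines through the other points $p_j$. Each added line is transverse to the shrunken curves. Its intersection points with them are close to the lines $u_j=0$, hence are labelled by $I$. We glue according to the edges which are not contained in $I$. By Lemma \ref{vanish}(c) and (d), we obtain a disc in $\G^g$. Its boundary is freely homotopic to the image of the cycle.
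\end{proof}

\subsection{Cycles of slides}

We now prove Theorem \ref{comb}. We say that two moves \textit{commute} if the square obtained by performing them in both orders is contractible in $\K(d,g)$. Two slides commute as soon as neither moves a pair contained in the support of the other. This follows from (C2) if the supports share at most one vertex, and from (C1) otherwise.

\begin{lemma}\label{tokens}
Place identical tokens on some of the positions $1,\ldots,n$, and let a step move a token to a free neighboring position. Then any closed sequence of steps becomes trivial modulo cancellation of inverse steps and commutation of steps on disjoint pairs of positions.
\end{lemma}

\begin{proof}
Two different steps to the left from the same configuration involve disjoint pairs of positions. By induction on the sum of the positions, all ways of pushing the tokens as far left as possible are equivalent. The lemma follows.
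\end{proof}

Let $a$, $b$, $c$ be neighbors of the vertex 1 in a graph which contains $ab$ but not $ac$. For each $p\in\{a,b,c\}$, the edge $ab$ can be replaced by $ac$ using slides within $\{1,a,b,c\}$ which move no pair containing 1, except perhaps $1p$:
\begin{itemize}
\item for $p=a$, take $a1\to ac$ and then $ab\to a1$;
\item for $p=c$, take $ab\to ac$ if $bc$ is an edge, and otherwise $c1\to ca$, then $ba\to bc$, then $cb\to c1$;
\item for $p=b$, exchange $b$ and $c$ in the previous path and reverse it.
\end{itemize}
By (C1) these three paths are homotopic. We call their class a \textit{rotation} on $\{a,b,c\}$, and each path its \textit{$p$-representative}. A \textit{cone} is a graph in which the vertex 1 is a neighbor of all the others.

\begin{lemma}\label{cones}
Any two cones in $\K(d,g)$ are joined by rotations, and any closed sequence of rotations between cones is contractible.
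\end{lemma}

\begin{proof}
\textit{Step 1: two rotations commute if the four pairs they exchange are distinct.} Let $J\ne J'$ be their triples. Choose $p\in J\setminus J'$ and $p'\in J'\setminus J$, and use the $p$- and $p'$-representatives. If $J$ and $J'$ share at most one vertex, then each slide of the first path commutes with each slide of the second. Otherwise $J\cap J'$ is a pair, and one of the rotations, say the first, does not move it. Its slides then move only pairs containing $p$, and have supports $\{1,p,q\}$ with $q\in J\cap J'$. The second path moves only $1p'$ and pairs inside $J'$. So the slides commute again.

\textit{Step 2: a closed sequence of rotations among three pairwise adjacent pairs is contractible.} If the pairs form a triangle, this follows from (C1). Otherwise they are $ab$, $ac$ and $ac'$. Using $a$-representatives, we get a closed sequence of slides which move edges at $a$ along $1b$, $1c$ and $1c'$. Let $\sigma$ be the slide $c'1\to c'c$ if $cc'$ is not an edge, and the constant path otherwise. It can be applied at each stage of the sequence, and it commutes with the slides along $1b$. Let $\mu$ be a slide along $1c$ or $1c'$. By (C1) for $\{1,a,c,c'\}$, the path $\sigma^{-1}\mu\sigma$ is homotopic to a sequence of slides of edges at $a$ along $1c$ and $cc'$. So our loop is freely homotopic to one in which edges at $a$ move like tokens on the segment $b,1,c,c'$. It is contractible by (C2) and Lemma \ref{tokens}.

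\textit{Step 3.} We list the pairs of $\{2,\ldots,n\}$ by induction on $n\le d$, so that consecutive pairs are adjacent. If the list for $n-1$ ends with $ab$, we append $an$ and then the other pairs containing $n$. Call a rotation \textit{elementary} if it exchanges two consecutive pairs. Elementary rotations connect all cones, and their closed sequences are contractible by Step 1 and Lemma \ref{tokens}.

For adjacent pairs $u$ and $v$, write $u\sim v$ if every rotation between cones which exchanges them is homotopic to a sequence of elementary ones. It remains to see that this always holds. If $u$, $v$, $w$ are pairwise adjacent, then $u\sim v$ and $v\sim w$ imply $u\sim w$. Indeed $u\to w$ has the same effect as $u\to v$ and $v\to w$ performed in a suitable order, and Step 2 applies. Assume the claim for the pairs of $\{2,\ldots,n-1\}$. This rule gives it for any two pairs containing $n$. Starting from $ab\sim an$, it then gives successively $ac\sim an$, $ac\sim cn$ and $cc'\sim cn$, for all $c,c'<n$ different from $a$.
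\end{proof}

\begin{proof}[Proof of Theorem \ref{comb}]
The \textit{height} of a graph is the number of vertices other than 1 which are not neighbors of 1. A \textit{pull} is a slide of the form $ba\to b1$. It lowers the height, and any connected graph which is not a cone admits one. Fix a cone $\Gamma_0$. We construct homotopy classes $\rho_\Gamma$ of paths from $\Gamma$ to $\Gamma_0$ such that
\begin{equation}\label{rho}
\rho_\Gamma=\mu\,\rho_{\Gamma'}
\end{equation}
for each slide or rotation $\mu$ from $\Gamma$ to $\Gamma'$. This proves the theorem. We argue by induction on the larger of the two heights. A slide between cones is a rotation, so Lemma \ref{cones} starts the induction.

For each graph $\Gamma$ of height $h>0$, choose a pull $\pi$ from $\Gamma$ to a graph $\Delta$, and put $\rho_\Gamma=\pi\rho_\Delta$. Let $\mu$ be a slide from $\Gamma$ to a graph $\Gamma'$ of height at most $h$. If the supports of $\mu$ and $\pi$ share at most one vertex, then these slides commute, $\pi$ is also a pull of $\Gamma'$, and the side of the square opposite to $\mu$ joins graphs of height less than $h$. Otherwise the union $I$ of the supports has at most four elements and spans a connected subgraph. Apply pulls inside $I$ to $\Delta$ and to $\Gamma'$, until 1 is a neighbor of all other elements of $I$. The two resulting graphs have height less than $h$, and they are equal or differ by a rotation inside $I$. The closed path obtained in this way is contractible by (C1).

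In both cases, (\ref{rho}) holds for $\mu$ as soon as it holds for the pulls starting at $\Gamma'$. When $\mu$ is itself a pull, this is known by induction. So (\ref{rho}) holds for all pulls starting at height $h$, and then for all slides.

Finally let $\mu$ be a rotation starting at $\Gamma$, and write $\pi$ as $ba\to b1$. The vertex $b$ is not a neighbor of 1, so it is not in the triple of $\mu$. Choose a representative of $\mu$ which does not move $1a$. All its slides commute with $\pi$, so (\ref{rho}) follows from the same relation at height $h-1$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{affine}]
By Theorem \ref{comb} and Proposition \ref{comparison}, the variety $\G^g$ is connected and simply connected. By Proposition \ref{structure}(1), so is $N_0\cap\G^g$. This smooth variety maps birationally, and with finite fibers, to the closure of $V_{d,g}\cap\Aff$. By Zariski's main theorem, it is a dense open subset of the smooth locus of the normalization.
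\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y\subset Y_{d,g}$ be the open set of reduced curves which do not contain $L_\infty$. It is enough to show that $Y$ is simply connected. Intersection with $L_\infty$ defines a morphism $r$ from $Y$ to the space $\PP^d$ of divisors of degree $d$ on $L_\infty$. Its general fiber is the variety of Theorem \ref{affine}.

Recall that the nodes of a nodal plane curve can be smoothed independently. So each connected partial normalization of genus $g$ of such a curve defines a smooth branch of $\overline V_{d,g}$, that is, a point of $Y_{d,g}$. Near a reduced divisor, nodal unions of $d$ lines thus give a local section of $r$. Near a divisor with one double point and $d-2$ simple points, so do nodal unions of a conic and $d-2$ lines. The other divisors form a set of codimension 2, and Lemma \ref{nori} gives $\pi_1(Y)=1$.
\end{proof}

\section{Some applications}\label{application}

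\subsection{Birational models}

\begin{cor}\label{models}
Any smooth projective variety birational to $V_{d,g}$ is simply connected. In particular it has irregularity zero, and any rational map from $V_{d,g}$ to an abelian variety is constant.
\end{cor}

\begin{proof}
This holds for a smooth compactification of $Y_{d,g}$ by Theorem \ref{main}, and the fundamental group is a birational invariant of smooth projective varieties.
\end{proof}

\subsection{Generators of the fundamental group}

Diaz and Harris described in \cite[Theorem 1.4]{DH2} the reduced curves which occur in codimension 1 in $\overline V_{d,g}\setminus V_{d,g}$. Such a curve is either nodal with one more node, or has geometric genus $g$ and, besides nodes, exactly one ordinary cusp, tacnode or triple point.

\begin{cor}
The group $\pi_1(V_{d,g})$ is generated by meridians around curves of these four kinds. The monodromy group of the family of normalizations over $V_{d,g}$ is generated by the Dehn twists along the vanishing cycles of the curves with one more node.
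\end{cor}

\begin{proof}
These meridians generate the kernel of the map to the fundamental group of the set of reduced curves in $Y_{d,g}$, and the latter group is trivial. Over a disc bounded by a meridian of one of the last three kinds, the geometric genus is constant, so the normalizations form a smooth family. Around a curve with one more node, the monodromy is a Dehn twist.
\end{proof}

\subsection{Divisor classes}

\begin{cor}
The divisor class group of the normalization of $\overline V_{d,g}$ is free abelian of finite rank.
\end{cor}

\begin{proof}
This group is $\mathrm{Pic}(Y_{d,g})$. It is a quotient of the Picard group of a smooth compactification, which is finitely generated by Corollary \ref{models}. A line bundle of order $m>1$ would define a connected covering of $Y_{d,g}$ of degree $m$.
\end{proof}

\section{Further questions}\label{further}

We have found generators of $\pi_1(V_{d,g})$, but not the relations between them. Computing these relations, or the rank of the class group, by our method would require moving discs as well as loops into $\G_d$. One would then have to control partial normalizations one codimension further than in Proposition \ref{split}, where points of multiplicity 4 appear. It would also be interesting to know whether Theorem \ref{affine} holds for all choices of distinct points $p_j$, and for the strata of nodal curves in the versal deformation of any plane curve singularity.

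\end{document}
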